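\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\s}{\mathfrak s}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Minimal triangulations of lens spaces]{Correction terms and minimal triangulations of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

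\begin{document}

\begin{abstract}
We give a lower bound for the number of tetrahedra in a triangulation of a rational homology $3$-sphere. The bound is an average, over the classes of a fixed odd prime order, of the differences of $d$-invariants that Levine, Ruberman and Strle used to study non-orientable surfaces. It implies that the complexity of the lens space $L(p,q)$ is three less than the sum of the partial quotients of $p/q$, as conjectured by Matveev and by Jaco and Rubinstein, for every odd prime $p$ and every $q$, and for a set of lens spaces of density one. These lens spaces also have the least complexity in their homology cobordism classes.
\end{abstract}
\maketitle

\section{Introduction}

Lens spaces have long been classified, but it is not known in general how many tetrahedra are needed to build one. Matveev's \emph{complexity} $c(M)$ of a closed orientable $3$-manifold is additive under connected sum, vanishes for $S^3$, $\mathbb{RP}^3$ and $L(3,1)$, and for every other irreducible manifold equals the least number of tetrahedra in a triangulation~\cite{matveev:complexity,matveev:book}. For $p\ge3$ and $0<q<p$, let $p/q=[a_1,\dots,a_l]$ be the continued fraction expansion with positive entries. Layered triangulations show that $c(L(p,q))\le a_1+\dots+a_l-3$. Matveev~\cite{matveev:complexity} and Jaco and Rubinstein~\cite{jr:layered} conjectured that
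\begin{equation}\label{E:conj}\tag{*}
c(L(p,q))=a_1+\dots+a_l-3 .
\end{equation}
Jaco, Rubinstein and Tillmann~\cite{jrt:lens,jrt:coverings} proved this for several infinite families with $p$ even, among them $L(2k,1)$. Their argument rests on the computation by Bredon and Wood~\cite{bredon-wood} of the minimal genus of a non-orientable surface in a lens space. Cha~\cite{cha} showed that $c(L(p,1))$ grows linearly, and Lackenby and Purcell~\cite{lackenby-purcell} showed that \eqref{E:conj} holds up to a universal multiplicative constant.

Non-orientable surfaces have two limitations here. There are none when $p$ is odd, and when $p$ is even their genus usually detects only part of the continued fraction. Levine, Ruberman and Strle~\cite{lrs}, building on work of Ni and Wu~\cite{ni-wu:genus}, identified the Bredon--Wood genus with twice the homology cobordism invariant
\[
\Delta(M,\phi)=\max\{d(M,\s+\phi)-d(M,\s)\mid \s\in\Spin^c(M)\},
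\]
where $d$ is the Ozsv\'ath--Szab\'o correction term~\cite{oz:boundary} and $\phi\in H^2(M;\Z)$ is the class of order $2$. This invariant makes sense for a class of any order. Our main result, proved in Section~\ref{S:proof}, says that its average over the classes of an odd prime order bounds the complexity.

\begin{thm}\label{T:main}
Let $M$ be a rational homology sphere, and let $m$ be an odd prime such that $H_1(M;\Z_m)\cong\Z_m$. Then
\[
c(M)+3\ \ge\ \frac{6m}{m^2-1}\sum_{m\phi=0}\Delta(M,\phi).
\]
\end{thm}

For a lens space, this average usually detects the whole continued fraction. Let $p_0=1,\ p_1=a_1,\ \dots,\ p_l=p$ be the numerators of the convergents of $p/q$, so that $p_i=a_ip_{i-1}+p_{i-2}$.

\begin{cor}\label{C:lens}
Suppose that some odd prime factor $m$ of $p$ divides none of $p_0,\dots,p_{l-1}$. Then \eqref{E:conj} holds, and no $3$-manifold smoothly homology cobordant to $L(p,q)$ has smaller complexity. The hypothesis is satisfied
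\begin{enumerate}
\item for every $q$, if $p$ is an odd prime, or more generally if $p$ has an odd prime factor $m\ge\sqrt p$;
\item for a proportion of the pairs $(p,q)$ with $p\le X$ that tends to $1$ as $X\to\infty$.
\end{enumerate}
\end{cor}

We do not prove \eqref{E:conj} for the remaining lens spaces, although \eqref{E:lensbound} below gives a lower bound for them when $p$ is not a power of $2$. Nor do we address the uniqueness of minimal triangulations.

The sum $a_1+\dots+a_l$ is the crossing number of the two-bridge link covered by $L(p,q)$, and the lower bound extends to other alternating knots.

\begin{cor}\label{C:alt}
If $K$ is an alternating knot with prime determinant and crossing number $N$, then its branched double cover has complexity at least $N-3$.
\end{cor}

The closest earlier work is that of Jaco, Rubinstein and Tillmann~\cite{jrt:lens}, who estimate the Euler characteristic of the normal surface dual to a mod $2$ cocycle, and that of Ni and Wu~\cite{ni-wu:triangulations}, who combine such estimates with correction terms. From~\cite{jrt:lens} we also take the ideas of counting degrees of edges on which the cocycle vanishes, and of improving a minimal triangulation by $4$--$4$ moves. The object dual to a mod $m$ cocycle is a folded surface in the sense of Turaev~\cite{turaev}; see also Hobkirk~\cite{hobkirk}. It is singular along a link, whereas correction terms give a sharp bound only when that link is a knot. The new steps are to join the components of the link at a controlled cost, and to average that cost over the multiples of the cocycle.

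Section~\ref{S:prelim} collects facts about minimal triangulations and assigns a width to each simplex. In Section~\ref{S:correction} we bound $\Delta$ from below for branched double covers of alternating links. In Section~\ref{S:bound} we bound it from above in terms of widths, and in Section~\ref{S:average} we average that bound. The result has an error term coming from edges on which the cocycle vanishes, which is controlled in Section~\ref{S:trivial}. Section~\ref{S:proof} deduces the theorem and its corollaries.

\section{Topological preliminaries}\label{S:prelim}

A triangulation is a finite set of tetrahedra with their faces glued in pairs; it need not be simplicial. The corners, edges and faces of a simplex are counted before identifications. The tetrahedra meet a neighborhood of an edge in a cyclic sequence of \emph{wedges}, whose number is the \emph{degree} of the edge.

Two triangulated solid tori will appear. Gluing two faces of one tetrahedron orientably, without creating an edge of degree one, gives a solid torus $S_1$. Its edges represent $x,2x,3x$, where $x$ generates $H_1(S_1)$, and the glued face has sides $x,x,2x$. Layering a second tetrahedron across the edge $2x$ gives a solid torus $S_2$. Its edges $x,2x,3x,4x$ have $5,3,3,1$ wedges in $S_2$.

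\begin{proposition}[\cite{jr:efficient,jrt:lens}]\label{P:minimal}
Let $\TT$ be a minimal triangulation of a closed orientable irreducible $3$-manifold, with $n\ge3$ tetrahedra.
\begin{enumerate}
\item $\TT$ has one vertex, and hence $n+1$ edges.
\item No face is a cone; that is, no face has two sides identified by a map fixing their common corner.
\item Every edge has degree at least $3$, and an edge of degree $3$ is the edge $2x$ of a copy of $S_2$ in $\TT$.
\end{enumerate}
\end{proposition}

In this section and in Sections~\ref{S:bound}--\ref{S:trivial}, we take $M$ and $m$ as in Theorem~\ref{T:main}, assume that $M$ is irreducible, and let $\TT$ be a minimal triangulation with $n\ge3$ tetrahedra. Fix a generator $\theta$ of $H^1(M;\Z_m)$. Since there is one vertex, $\theta$ is represented by a unique cocycle. We \emph{label} the corners of each simplex by elements of $\Z_m$ whose differences are the values of $\theta$; the labels are defined up to a common constant.

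A simplex is \emph{trivial} if all its labels agree. The trivial simplices form a subcomplex $Z$. A face is \emph{flat} if it has two distinct labels, and \emph{full} if it has three. A tetrahedron has \emph{type} $0$, $1$, $2$, $3$ or $4$ according as its labels have the pattern
\[
abcd,\qquad aabc,\qquad aabb,\qquad aaab,\qquad aaaa .
\]
Let $n_i$ be the number of tetrahedra of type $i$, and $e_0$ the number of trivial edges. There are $\frac12n_3+2n_4$ trivial faces, so
\begin{equation}\label{E:g}
g:=1-\chi(Z)=e_0-\tfrac12n_3-n_4 .
\end{equation}

We use two subgraphs of the dual graph of $\TT$. The graph $\Gamma^+$ consists of the non-trivial tetrahedra and faces. The graph $\Gamma\subset\Gamma^+$ consists of the tetrahedra of types $0$ and $1$ and the full faces. In $\Gamma$, a vertex of type $0$ has valence $4$ and a vertex of type $1$ has valence $2$. Let $\kappa$ be the number of components of $\Gamma$. \emph{Among all minimal triangulations of $M$, we choose $\TT$ to minimize $e_0$, and subject to that, to minimize $\kappa$.}

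\begin{lemma}\label{L:connected}
The graph $\Gamma^+$ is connected, and hence so is $M\smallsetminus Z$.
\end{lemma}

\begin{proof}
All tetrahedra around a non-trivial edge lie in one component of $\Gamma^+$. Restricting $\theta$ to the edges belonging to one component, and extending by zero, gives a non-zero cocycle. Distinct components give independent cocycles, but the space of cocycles is $H^1(M;\Z_m)\cong\Z_m$.
\end{proof}

\subsection{Widths}
Fix $k\in\{1,\dots,m-1\}$, and place a corner with label $a$ at the point $ka/m$ of the circle $\R/\Z$. No two corners are antipodal, since $m$ is odd.

\begin{definition}
A simplex $\sigma$ is \emph{singular} if its corners do not lie in a half-circle. Its \emph{width} $r(\sigma)$ is $\frac12$ if it is singular, and otherwise is the length of the shortest arc containing its corners.
\end{definition}

The width of a face is half the sum of the widths of its sides. A singular tetrahedron has exactly two singular faces. If these are $PQR$ and $PQS$, then $R$ and $S$ lie in the arc antipodal to the short arc $PQ$. We may assume that the cyclic order is $P,Q,R,S$, and then the widths of the edges are
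\begin{equation}\label{E:gaps}
PQ=z,\quad QR=a,\quad RS=w,\quad SP=b,\quad QS=a+w,\quad PR=b+w,
\end{equation}
with $z+a+w+b=1$ and $0\le w<z$. In any tetrahedron, singular or not, at least two faces have the same width as the tetrahedron.

For a quantity $X$ depending on $k$, write
\[
\av X=\frac{12m}{m^2-1}\sum_{k=1}^{m-1}X(k).
\]
The width of a non-trivial edge $e$ takes each of the values $\frac1m,\dots,\frac{m-1}{2m}$ twice. Therefore
\begin{equation}\label{E:means}
\av{r(e)}=3,\qquad \av{r(e)^2}=1,\qquad
\av{r(f)}=\begin{cases}9/2& f\text{ a full face},\\ 3& f\text{ a flat face}.\end{cases}
\end{equation}
The average width of a tetrahedron depends on the arithmetic of its labels. The next lemma provides a combination of widths that can be bounded uniformly.

\begin{lemma}\label{L:flip}
Let $t$ be a tetrahedron of type $0$, and divide its faces into two pairs. Let $\mu$ be the larger width in the first pair and $\mu'$ the larger width in the second. Then $\av{r(t)-\mu-\mu'}\le-4$.
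\end{lemma}

\begin{proof}
Let $e$ and $e'$ be the edges common to the first and the second pair, and let $e_1,\dots,e_4$ be the other edges. Put
\[
A=2\mu+2\mu'-2r(t)-r(e)-r(e'),\qquad
B=\sum_{i=1}^4 r(e_i)^2-r(e)^2-r(e')^2 .
\]
We claim that $A\ge B$ for each $k$. This suffices, since $\av B=2$ and $\av{r(e)+r(e')}=6$.

If $t$ is not singular, lift its corners to real numbers $x_0,\dots,x_3$ in an interval of length $r(t)$, with $e=x_0x_1$. Let $U=|x_0+x_1-x_2-x_3|\le1$. Then $B=U^2$, and we check that $A=U$. Up to symmetry there are two cases. If $x_0\le x_2\le x_3\le x_1$, then $\mu=r(t)$ and $\mu'=\max(x_3-x_0,x_1-x_2)$, so $A=|(x_3-x_0)-(x_1-x_2)|$. If $x_0$ is least and $x_2$ is greatest, then $\mu=\mu'=r(t)$, so $A=x_2+x_3-x_0-x_1$.

If $t$ is singular, \eqref{E:gaps} gives the following values.
\[
\begin{array}{c|c|c|c}
e,\ e' & \mu,\ \mu' & A & B\\ \hline
PQ,\ RS & \frac12,\ w+\max(a,b) & 1-2z+|a-b| & 1-2z+(a-b)^2\\[2pt]
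QR,\ SP & \frac12,\ \frac12 & 2w+(z-w) & 2w+(z-w)^2\\[2pt]
QS,\ PR & \frac12,\ \frac12 & -2w+(z+w) & -2w+(z+w)^2
\end{array}
\]
In every case $A-B=U-U^2$ for some $U\in[0,1]$.
\end{proof}

\section{Heegaard Floer correction terms for alternating links}\label{S:correction}

Let $Y$ be the branched double cover of a link with a connected, reduced alternating diagram. Let $E$ be the edge set of a Tait graph of the diagram, oriented arbitrarily. The lattice $\Z^E$ contains the lattices $\CC$ of integral cuts and $\FF$ of integral flows, each the orthogonal complement of the other. The orthogonal projection $\pi\colon\Z^E\to\CC^*$ is onto. Since $\CC$ is the Goeritz lattice,
\[
H:=H^2(Y;\Z)\cong\CC^*/\CC\cong\Z^E/(\CC\oplus\FF).
\]
In particular each edge $e$ has a class $[e]\in H$.

By Ozsv\'ath and Szab\'o~\cite[Theorem 3.4]{oz:double}, $\Spin^c(Y)$ is identified with the set of characteristic vectors in $\CC^*$ modulo $2\CC$. The class of $\xi\in\CC^*$ acts by adding $2\xi$, and for one orientation of $Y$,
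\begin{equation}\label{E:d}
4d(Y,\s)=\min_{v\in\s}|v|^2-\rank\CC .
\end{equation}
Conjugation symmetry gives $\Delta(Y,\phi)=\Delta(Y,-\phi)=\Delta(-Y,\phi)$, so signs and orientations will not matter. The use of the vectors $\{\pm1\}^E$ in the next proof follows Greene~\cite{greene}.

\begin{proposition}\label{P:lower}
Suppose that $m$ is an odd prime and $H/mH\cong\Z_m$. Then
\[
\frac{6m}{m^2-1}\sum_{m\phi=0}\Delta(Y,\phi)\ \ge\ \#\{e\in E\mid [e]\notin mH\}.
\]
\end{proposition}

\begin{proof}
If $v\in\{\pm1\}^E$, then $\pi(v)$ is characteristic and attains the minimum in \eqref{E:d}. Indeed, for $y\in\CC$,
\[
|\pi(v)+2y|^2-|\pi(v)|^2=4\sum_e(v_ey_e+y_e^2)\ge0 .
\]

Represent $\phi$ by $x\in\Z^E$, and write $x=\xi+\eta$ with $\xi=\pi(x)$. By rounding a potential for $\xi$, we may subtract an integral cut from $x$ so that $|\xi_e|<1$ for all $e$. By the integrality theorem for flows, we may also subtract an integral flow so that $|\eta_e|<1$ for all $e$. Now $x_e\in\{0,\pm1\}$, and if $x_e\neq0$ it has the sign of $\xi_e$. Choose $v\in\{\pm1\}^E$ with $v_e\xi_e=|\xi_e|$. Then $v-2x$ also lies in $\{\pm1\}^E$, so
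\[
\Delta(Y,\phi)\ge\tfrac14\bigl(|\pi(v)|^2-|\pi(v)-2\xi|^2\bigr)=\sum_e|\xi_e|(1-|\xi_e|).
\]

Each summand depends only on $\xi_e$ modulo $1$, which is the pairing of $\phi$ with $[e]$ under the non-degenerate form on $\CC^*/\CC$. If $[e]\notin mH$, this pairing takes each value $j/m$ once as $\phi$ ranges over the $m$-torsion subgroup. Finally, $\sum_{j=0}^{m-1}\frac jm(1-\frac jm)=\frac{m^2-1}{6m}$.
\end{proof}

\begin{example}\label{E:twobridge}
The standard alternating diagram of the two-bridge link of slope $p/q$ has a Tait graph built as follows. Start with $a_1$ edges in series, add $a_2$ edges in parallel with the resulting two-terminal network, then $a_3$ edges in series, and so on. Identify the terminals at the end if $l$ is odd.

In $H$ the classes $[e]$ obey both of Kirchhoff's laws with unit resistances. Let $h$ be the class of the first edge. By induction, the total current and voltage after stage $i$ are $p_ih$ and $p_{i-1}h$ in some order, and each edge added at stage $i$ has class $\pm p_{i-1}h$. Thus $h$ generates $H\cong\Z_p$. For an odd prime $m$ dividing $p$, the number of edges counted in Proposition~\ref{P:lower} is therefore the sum of those $a_i$ for which $m\nmid p_{i-1}$.
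\end{example}

\section{Rational genus bounds from a triangulation}\label{S:bound}

We return to $M$ and $\TT$. Let $K\subset M$ be a knot of order $m$ in homology, and let $F$ be a connected oriented surface, properly embedded in its exterior, whose boundary is homologous to $mK$ in a neighborhood of $K$. Ni and Wu~\cite[Theorem 1.1]{ni-wu:genus} proved that
\begin{equation}\label{E:niwu}
\Delta(M,\PD[K])\le1-\chi(F)/m .
\end{equation}
We use the form stated in~\cite[Section 7]{lrs}, which allows $F$ to be a disk. In that case $K$ is a core of a lens space summand, and both sides equal $1-1/m$.

A \emph{folded surface} consists of an oriented link $K$ and a cooriented surface, properly embedded in $M\smallsetminus K$, that meets each small meridian disk of $K$ in $m$ radii, all cooriented in the direction of the meridian. We write $F$ for its intersection with the exterior of $K$. Suppose that $K$ is a knot of order $m$ and that $F$ has no closed components. The boundary of each component is a positive multiple of $K$ that vanishes in $H_1(M)$, and these multiples add up to $mK$. Hence $F$ is connected and \eqref{E:niwu} applies.

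Let $\beta\colon H^1(M;\Z_m)\to H^2(M;\Z)$ be the Bockstein homomorphism. It is an isomorphism onto the $m$-torsion subgroup. In the sums below, $e$, $f$ and $t$ range over the edges, faces and tetrahedra of $\TT$.

\begin{proposition}\label{P:upper}
For each $k\in\{1,\dots,m-1\}$ and each spanning tree $T$ of $\Gamma^+$,
\[
\Delta(M,\beta(k\theta))\le\sum_f r(f)-\sum_e r(e)+\sum_t r(t)-2\sum_{f\in T}r(f).
\]
\end{proposition}

\begin{proof}
We construct a folded surface and then modify it twice.

\emph{Step 1: the initial surface.} Lift $k\theta$ to the integral cochain $\tilde\theta$ with values in $(-m/2,m/2)$. On a non-singular simplex $\sigma$, this cochain is the differential of an affine function with integer values at the corners. Take its $mr(\sigma)$ half-integer level sets, cooriented in the increasing direction. The boundary of a singular face now carries $m$ coherently cooriented points, and we join them to the center of the face.

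Consider a singular tetrahedron, with the notation of \eqref{E:gaps}. The affine functions on the non-singular faces $QRS$ and $PRS$ combine into a function that is monotone along both paths $QRP$ and $QSP$. Each of its level sets is a single arc from one path to the other. Together with the arcs crossing $PQ$, these give $m$ arcs on the boundary of the tetrahedron, running between the centers of the two singular faces. Join the centers by an unknotted arc in the tetrahedron, and span the $m$ arcs by half-disks arranged around it like the pages of a book.

The result is a folded surface. Its link $K$ is dual to the cocycle $\delta\tilde\theta/m$, so $\PD[K]=\pm\beta(k\theta)$. A closed component of $F$ would cross some edge, always in the same direction. Since every edge is a loop and $H_2(M;\Z)=0$, there is no such component.

The numbers of singular faces and of singular tetrahedra are equal; call this number $s$. The surface $F$ has a cell structure with $m\sum r(e)+ms$ vertices, $m\sum r(f)+\frac32ms$ edges and $m\sum r(t)+\frac12ms$ disks. Hence
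\begin{equation}\label{E:chi}
-\chi(F)/m=\sum_f r(f)-\sum_e r(e)-\sum_t r(t).
\end{equation}

\emph{Step 2: adding circles.} Let $t$ be a non-singular tetrahedron of $\Gamma^+$, and view it as a ball crossed by $j=mr(t)$ horizontal disks. Remove a central subdisk from each, and pinch the $j$ new boundary curves together into one horizontal circle. Span that circle by $m-j$ parallel disks with the opposite coorientation. This adds an unknotted component to $K$ and changes $-\chi(F)/m$ by $2r(t)-1$. Do this in every such tetrahedron. Each tetrahedron of $\Gamma^+$ now contains exactly one arc or circle of $K$, which we call its \emph{strand}.

\emph{Step 3: adding bands.} Let $f$ be a non-singular face in $T$. It contains $j=mr(f)>0$ parallel arcs of the surface. Choose a segment in the interior of $f$ that crosses each of them once. In each of the two adjacent tetrahedra there is a triangle with this segment as its base and its apex on the strand, meeting the surface in $j$ arcs from the base to the apex.

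The triangles for different faces can be taken disjoint. In a non-singular tetrahedron the segments are disjoint and cross the level circles monotonically. We may therefore regard them as arcs on distinct meridians of the ball, and use vertical triangles. In a singular tetrahedron, regard the strand as the polar axis. There are at most two segments; they cross the pages monotonically and miss the pages that meet $PQ$. We may therefore regard them as arcs on distinct parallels, and use horizontal triangles.

A regular neighborhood of the two triangles at $f$ is a ball meeting $K$ in two arcs. It contains $j$ rectangles joining these arcs, and $m-j$ half-disks attached to each arc. On its boundary we see a quadrilateral whose sides have multiplicities $j,m-j,j,m-j$. This pattern has a second filling of the same kind, with the roles of $j$ and $m-j$ exchanged. Passing to it performs an oriented band move on $K$ and replaces $2m-j$ disks by $m+j$ disks. Thus $-\chi(F)/m$ increases by $1-2r(f)\ge0$.

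Go through the non-singular faces of $T$ in turn, and make this move whenever the strands on the two sides lie on different components of $K$. The strands on the two sides of a singular face are already connected, so at the end $K$ is a knot. Its homology class has not changed. Every piece of surface introduced in Steps 2 and 3 abuts $K$, so there are still no closed components.

The quantity $1-2r$ vanishes on singular simplices, and $T$ has one more vertex than it has edges. The total change in $-\chi(F)/m$ is therefore at most
\[
\sum_{t\in\Gamma^+}(2r(t)-1)+\sum_{f\in T}(1-2r(f))=2\sum_t r(t)-2\sum_{f\in T}r(f)-1 .
\]
Adding this to \eqref{E:chi} and applying \eqref{E:niwu} completes the proof.
\end{proof}

\section{Averaging the genus bounds}\label{S:average}

Proposition~\ref{P:upper} is strongest when the tree uses wide faces, so we let the tree depend on $k$. The trees come from an ordering of the vertices of $\Gamma$, which does not depend on $k$.

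Let $C$ be a component of $\Gamma$. Choose an edge $f_C$ of $C$ and subdivide it by a new vertex, the \emph{root}. Decompose the resulting graph into blocks, counting a loop as a block. All valences are even, so there are no bridges. A vertex that lies in two blocks has type $0$ and has two half-edges in each; we call it \emph{separating}. The \emph{base} of a block is its vertex nearest to the root. The base has valence $2$ in the block, and each vertex of $C$ is a non-base vertex of exactly one block.

In each block other than a loop, split the base into two vertices of valence one. Joining these by an edge gives a $2$-connected graph. By the $st$-numbering theorem~\cite{lec}, we can therefore order the vertices so that the two copies of the base come first and last, and every other vertex has an earlier and a later neighbor. Fix these orders. For a vertex $t$ of $C$, consider the block in which $t$ is not the base. Call the edges at $t$ in that block \emph{lower} or \emph{upper} according as they lead to earlier or later vertices. We say that $t$ is \emph{unbalanced} if it has three lower edges or three upper edges. Let $u(C)$ be the number of unbalanced vertices of $C$, and put $u=\sum_Cu(C)$.

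\begin{lemma}\label{L:cut}
Let $f$ and $f'$ be the two faces of a separating vertex that lie in one block. Then $r(f)=r(f')$ for every $k$.
\end{lemma}

\begin{proof}
Fix a non-zero $d\in\Z_m$. The full faces having an odd number of sides with value $\pm d$ form a mod $2$ cycle in $\Gamma$. Indeed, each edge of a tetrahedron of type $0$ lies in two of its faces, and the two full faces of a tetrahedron of type $1$ have the same labels.

A mod $2$ cycle contains both of $f,f'$ or neither. So, up to sign, the values on the sides of $f$ and $f'$ either agree or have the form $a,a,d$ and $b,b,d$. In the second case $d=\pm2a=\pm2b$, and they agree after all.
\end{proof}

\begin{proposition}\label{P:average}
We have $\av{\Delta(M,\beta(k\theta))}\le 2n_0-\frac12u+3\kappa+3g+3$.
\end{proposition}

\begin{proof}
For a vertex $t$ of $\Gamma$, let $\mu^-(t)$ and $\mu^+(t)$ be the largest widths of a lower and of an upper edge at $t$. Selecting a widest lower edge at each vertex of $C$ gives a tree in which the root is a leaf. Deleting the root leaves a spanning tree of $C$ of total width $\sum_{t\in C}\mu^-(t)-r(f_C)$. The upper edges give a second spanning tree in the same way.

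By Lemma~\ref{L:connected}, there is a set $T_0$ of $\kappa+n_2+n_3-1$ flat faces, independent of $k$, that extends any choice of spanning trees of the components of $\Gamma$ to a spanning tree of $\Gamma^+$. Apply Proposition~\ref{P:upper} once with the lower trees and once with the upper trees, and take the mean. This bounds $\Delta(M,\beta(k\theta))$ by
\begin{equation}\label{E:twotrees}
\sum_fr(f)-\sum_er(e)+\sum_tr(t)-\sum_{t\in\Gamma}\bigl(\mu^-(t)+\mu^+(t)\bigr)+2\sum_Cr(f_C)-2\sum_{f\in T_0}r(f).
\end{equation}

We estimate $\av{r(t)-\mu^-(t)-\mu^+(t)}$ for $t\in\Gamma$. If $t$ has type $1$ or is unbalanced, then one of $\mu^\pm(t)$ equals $r(t)$ and the other is the width of a fixed full face, so the value is $-9/2$. If $t$ has two lower and two upper edges, the value is at most $-4$ by Lemma~\ref{L:flip}. Otherwise $t$ is separating. Pairing its faces by blocks, Lemmas~\ref{L:flip} and~\ref{L:cut} give $\av{r(t)}-9\le-4$. Since $t$ has one lower and one upper edge, the value is again at most $-4$.

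By \eqref{E:means}, a tetrahedron of type $0,1,2,3,4$ contributes $9,\frac{15}2,6,\frac92,0$ respectively to $\av{\sum_fr(f)}$. Also $\av{r(t)}=3$ for types $2$ and $3$. Applying $\av{\,\cdot\,}$ to \eqref{E:twotrees} therefore gives at most
\[
5n_0-\tfrac12u+3n_1+9n_2+\tfrac{15}2n_3-3(n+1-e_0)+9\kappa-6(\kappa+n_2+n_3-1).
\]
By \eqref{E:g}, this equals $2n_0-\frac12u+3\kappa+3g+3$.
\end{proof}

If there are no trivial edges, then $n_0=n$, $\kappa=1$ and $g=0$. The bound is then at most $2n+6$, which is the inequality of Theorem~\ref{T:main}.

\section{Trivial edges}\label{S:trivial}

In general, the tetrahedra that contain trivial edges must pay for the terms in $\kappa$ and $g$. The goal of this section is the following estimate.

\begin{proposition}\label{P:trivial}
We have $3\kappa+3g-\frac12u\le2(n-n_0)+3$.
\end{proposition}

Put $D=\sum(\deg e-4)$, where the sum is over the trivial edges. Their degrees add up to $n_1+2n_2+3n_3+6n_4$, so \eqref{E:g} gives
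\begin{equation}\label{E:4g}
4g=n_1+2n_2+n_3+2n_4-D\le2(n-n_0)-n_1-D .
\end{equation}

\begin{lemma}\label{L:degree}
The trivial edge of a tetrahedron of type $1$ has degree at least $4$. The number of such edges of degree at least $5$ is at most $D$. In particular $D\ge0$.
\end{lemma}

\begin{proof}
A trivial edge of degree $3$ is the edge $2x$ of a copy of $S_2$. As $m$ is odd, this whole solid torus is trivial, which proves the first statement. Two such solid tori cannot share a tetrahedron, since they would then make up all of $\TT$. Transfer the term $-1$ of each trivial edge of degree $3$ to the edge $x$ of its solid torus. An edge receiving $j\ge1$ such terms has degree at least $5j\ge4+j$, and at least $5+j$ if it also lies in a tetrahedron of type $1$.
\end{proof}

Call a component $C$ of $\Gamma$ \emph{essential} if $\theta$ is non-zero on some loop in the graph $C\subset M$. Let $n_1(C)$ be the number of its vertices of type $1$.

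\begin{lemma}\label{L:inessential}
If $C$ is not essential, then $n_1(C)+\frac12u(C)\ge3$.
\end{lemma}

\begin{proof}
We can choose the labels on the tetrahedra of $C$ so that they agree across every face of $C$. If $n_1(C)=0$, then $C$ is the whole dual graph, which is essential. So $C$ contains a tetrahedron $t$ with labels $a,a,b,c$.

Start at the flat face $aab$ of $t$ and rotate about one of its sides $ab$, passing through full faces, until a flat face is reached. If we end in $t$, then we end at the other side $ab$ of the same face. That face is then a cone, contrary to Proposition~\ref{P:minimal}. Hence another tetrahedron of $C$ has a flat face with label set $\{a,b\}$. The same holds for $\{a,c\}$. In particular $n_1(C)\ge2$, and we may assume equality. The second tetrahedron of type $1$ then also has labels $a,a,b,c$. If $C$ had no other vertex, the edge $bc$ would have degree $2$. So $C$ has a vertex of type $0$.

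For two distinct labels, the faces of $C$ containing both form a mod $2$ cycle. Two faces of a separating vertex in the same block would therefore have the same label set, which is impossible in a tetrahedron of type $0$. Thus there is only one block. Its first vertex of type $0$ is preceded only by a path starting at the root, so it has exactly one lower edge. Likewise the last vertex of type $0$ has exactly one upper edge. These two vertices are distinct and unbalanced, so $u(C)\ge2$.
\end{proof}

\subsection{A homological constraint}
Essential components can be smaller than this, but their number is limited by the homology of $Z$. All coefficients in this subsection are in $\Z_m$.

Orient a trivial edge $z$, and give its ends the label $0$ in every wedge. The faces around $z$ then have third labels $y_1,y_2,\dots$ in cyclic order. If the wedge between $y_i$ and $y_{i+1}$ belongs to a tetrahedron $t$ of type $1$, define the $1$-cycle
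\[
J(t)=\tfrac12(y_{i+1}-y_i)\,z\neq0 .
\]
For a component $C$ of $\Gamma$, let $J(C)$ be the sum of $J(t)$ over its vertices of type $1$.

A \emph{neck} is a trivial edge with exactly two wedges of type $1$ and all other wedges of type $2$. The two tetrahedra of type $1$ at a neck have opposite values of $J$. We say that the neck \emph{joins} their components, and we call the equivalence classes of components generated by this relation \emph{clusters}. A cluster is \emph{essential} if it contains an essential component. Let $\Lambda$ be the number of components that lie in essential clusters.

\begin{lemma}\label{L:relation}
If $\sum_C\lambda_CJ(C)=0$ in $H_1(Z)$, then $\lambda_C$ takes the same value on all components that lie in essential clusters. Moreover, $g\ge\Lambda-1$.
\end{lemma}

\begin{proof}
Choose a corner of each full face and of each tetrahedron, and let $\rho$ of that simplex be the label of the chosen corner. For a flat face, let $\rho$ be half the sum of its two distinct labels. Define the $2$-chain
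\[
\sigma_C=\sum_{t\in C}\ \sum_{f\subset\partial t}\bigl(\rho(f)-\rho(t)\bigr)f ,
\]
where $f$ has the boundary orientation, and each difference is computed from the labels of $t$.

To find the coefficient of an edge $e$ in $\partial\sigma_C$, normalize the labels in its wedges so that its initial point has label $0$. Up to an overall sign convention, the coefficient is the sum of the increments of $\rho$ from one face to the next, over the wedges that belong to $C$. If $e$ is non-trivial, these wedges either go all the way around $e$ or form runs between flat faces. Every flat face at $e$ has $\rho=\theta(e)/2$, so the sum is zero. If $e$ is trivial, the faces at the wedges in $C$ have $\rho=y_i/2$. Hence $\partial\sigma_C=J(C)$.

The intersection number of $\sigma_C$ with a loop in $C$ is the total increment of $\rho(t)$ along the loop. Up to an overall sign, this is the value of $\theta$ on the loop. Loops in other components of $\Gamma$ miss $\sigma_C$.

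Given a relation as in the statement, add a $2$-chain in $Z$ to $\sum\lambda_C\sigma_C$ to obtain a cycle. Its Poincar\'e dual is a multiple of $\theta$. Evaluating on loops shows that $\lambda_C$ is the same for all essential components. A neck lies in no trivial face, so its coefficient in $\sum\lambda_CJ(C)$ is zero. Hence $\lambda_C$ is constant on clusters. This proves the first statement, and shows that $\dim H_1(Z)\ge\Lambda-1$.

We have $g=\dim H_1(Z)-\dim H_2(Z)$. Since $M\smallsetminus Z$ is connected, $H_2(Z)$ injects into $H_2(M)\cong\Z_m$. So $g\ge-1$, which settles the case $\Lambda=0$. If $\Lambda>0$, the generator of $H_2(M)$ has non-zero intersection with a loop disjoint from $Z$. Then $H_2(Z)=0$ and $g\ge\Lambda-1$.
\end{proof}

\subsection{Edges of degree four}
A tetrahedron of type $1$ is \emph{free} if its trivial edge is not a neck. A \emph{plug} is an essential cluster with exactly one free tetrahedron, and the trivial edge of that tetrahedron is the \emph{edge of the plug}. The next lemma is where we use the choice of $\TT$ among minimal triangulations.

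\begin{lemma}\label{L:plug}
Suppose that the edge $z$ of a plug has degree $4$. Then the other three wedges at $z$ belong to free tetrahedra of type $1$, all in one component of $\Gamma$.
\end{lemma}

\begin{proof}
Let $t_i$ be the tetrahedron of the wedge between $y_i$ and $y_{i+1}$, with indices modulo $4$, and let $t_1$ be the free tetrahedron of the plug. Then $y_1$ and $y_2$ are distinct and non-zero.

We first show that the $t_i$ are distinct. The tetrahedron $t_1$ has only one trivial edge, so it occurs once. If $t_3$ equals $t_2$ or $t_4$, it is a copy of $S_1$ whose glued face contains a trivial edge. It is then trivial, whereas $t_2$ and $t_4$ are not. If $t_2=t_4$, this tetrahedron has type $2$ or $3$. Type $2$ gives $y_3=y_2$ and $y_4=y_1$, which makes $z$ a neck. Type $3$ gives $y_1=y_2$. Both are impossible.

The $t_i$ therefore form an octahedron, with identifications only on its boundary. Its axis is $z$, and its equatorial corners $w_i$ have labels $y_i$. Replacing $z$ by $w_1w_3$ or by $w_2w_4$ gives another minimal triangulation. Since $e_0$ cannot decrease, $y_3=y_1$ and $y_4=y_2$. So all four $t_i$ have type $1$ and are free. In particular $t_2,t_3,t_4$ are not in the plug.

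Now replace $z$ by $w_2w_4$. This leaves $e_0$ unchanged, and the four new tetrahedra have type $1$. In the old graph $\Gamma$, each $t_i$ connects a northern face of the octahedron to the southern face below it. In the new graph, the northern faces of $t_1$ and $t_4$ are connected to each other, as are their southern faces, and likewise for $t_2$ and $t_3$.

Since $\Gamma$ has no bridges, the reconnection at $t_1$ and $t_4$ merges two components into one. As $\kappa$ cannot decrease, the reconnection at $t_2$ and $t_3$ must then split a component. Neither $t_2$ nor $t_3$ is in the component of $t_1$, so they lie in the same component of the old graph. Using $w_1w_3$ instead gives the same conclusion for $t_3$ and $t_4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:trivial}]
Define the \emph{balance} of a component by
\[
b(C)=n_1(C)+\tfrac12u(C)-
\begin{cases}2&\text{if $C$ lies in an essential cluster},\\ 3&\text{otherwise.}\end{cases}
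\]
Lemma~\ref{L:relation} gives $3g\le4g+1-\Lambda$. Combining this with \eqref{E:4g}, we obtain
\[
3\kappa+3g-\tfrac12u\le2(n-n_0)+1-D-\sum_Cb(C).
\]
It remains to prove that
\begin{equation}\label{E:balance}
D+\sum_Cb(C)\ge-2 .
\end{equation}

By Lemma~\ref{L:inessential}, a component outside the essential clusters has $b(C)\ge0$. Consider an essential cluster with $h$ components and $\nu$ free tetrahedra. It has at least $h-1$ necks, so its total balance is at least
\[
2(h-1)+\nu-2h=\nu-2.
\]
If $\nu=0$, the sum of $J(C)$ over the cluster vanishes. By Lemma~\ref{L:relation} there is then no other essential cluster, and \eqref{E:balance} holds. We may therefore assume that only plugs have negative total balance. Each has balance at least $-1$, so we may also assume that there are at least three plugs.

The sum of $J(C)$ over a plug is a non-zero multiple of its edge. Two plugs with the same edge would give a relation whose coefficients are non-zero on them and zero on a third plug, contrary to Lemma~\ref{L:relation}. So distinct plugs have distinct edges. By Lemma~\ref{L:degree}, the term $D$ compensates for all plugs whose edges have degree at least $5$.

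Assign each remaining plug to the component provided by Lemma~\ref{L:plug}. An essential cluster that receives $j\ge1$ plugs has at least $3j$ free tetrahedra, so its total balance is at least $3j-2\ge j$. A component $C$ outside the essential clusters that receives $j\ge1$ plugs has $n_1(C)\ge3j$. Hence $b(C)\ge j$, unless $j=1$ and $n_1(C)=3$. In that last case $J(C)$ is a multiple of the edge of the plug. This gives a relation with a non-zero coefficient on that plug and on no other, because the four values $J(t_i)$ add up to zero. Lemma~\ref{L:relation} rules this out. Thus every plug is compensated, and \eqref{E:balance} follows.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Exactly one prime summand of $M$ has $m$-torsion in its homology. Since $c$ and $d$ are additive, we may replace $M$ by that summand, which is irreducible.

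If $M$ has a triangulation with at most two tetrahedra, then it is $L(3,1)$, $L(5,2)$, $L(5,1)$ or $L(7,2)$, of complexity $0$, $1$, $2$ or $2$ respectively~\cite{matveev:book}. Formula \eqref{E:d} gives $\sum_\phi\Delta(M,\phi)=\frac43,\frac{16}5,4,\frac{40}7$ in these cases, and the theorem holds with equality.

Otherwise, choose $\TT$ as in Section~\ref{S:prelim}, so that $n=c(M)$. Since $\Delta(M,0)=0$, Propositions~\ref{P:average} and~\ref{P:trivial} give
\[
\frac{12m}{m^2-1}\sum_{m\phi=0}\Delta(M,\phi)=\av{\Delta(M,\beta(k\theta))}\le2n+6. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:lens}]
The group $H^2$ and the function $\Delta$ are invariant under smooth homology cobordism. Let $M$ be homology cobordant to $L(p,q)$, and let $m$ be any odd prime factor of $p$. Theorem~\ref{T:main}, Proposition~\ref{P:lower} and Example~\ref{E:twobridge} give
\begin{equation}\label{E:lensbound}
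c(M)\ \ge\ -3+\sum_{m\nmid p_{i-1}}a_i .
\end{equation}
Under the hypothesis of the corollary, this matches the upper bound for $L(p,q)$ from layered triangulations.

To prove (1) and (2), let $s_0=q,\ s_1,\ \dots,\ s_{l-1}=1,\ s_l=0$ be the remainders in the Euclidean algorithm for $p/q$. For $0\le i<l$,
\[
qp_i\equiv\pm s_i\pmod p\qquad\text{and}\qquad p=p_{i+1}s_i+p_is_{i+1}>p_is_i .
\]
Hence $d=\gcd(p_i,p)$ divides $s_i$, and $d^2<p$. This proves (1).

Now fix $p$ and an odd prime factor $m$. We count the values of $q$ for which $m$ divides some $p_i$ with $i<l$. For a given divisor $d$ of $p$ with $m\mid d$, there are at most $(p/d^2)(1+\log p)$ possible pairs $(p_i,s_i)$. Each allows at most $2d$ values of $q$. Summing over $d$ gives at most $2p(1+\log p)^2/m$ values of $q$.

All but $o(X)$ of the integers $p\le X$ have a prime factor greater than $(\log X)^3$, and these $p$ contribute $O(X^2/\log X)$ exceptional pairs. The other $p$ contribute $o(X^2)$ pairs. The total number of pairs is asymptotic to $3X^2/\pi^2$, which proves (2).
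\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:alt}]
Take a reduced alternating diagram of $K$, and let $m$ be the determinant, so that $H\cong\Z_m$. If $[e]=0$, then the unit vector $e$ is the sum of an integral cut and an integral flow. These are orthogonal, so one of them vanishes, and $e$ is a bridge or a loop. A reduced diagram has no such edges. Proposition~\ref{P:lower} therefore counts every crossing, and Theorem~\ref{T:main} gives the result.
\end{proof}

\begin{example}
Corollary~\ref{C:lens} applies to $L(p,1)$ whenever $p$ has an odd prime factor. Together with the even case~\cite{jrt:lens}, this gives $c(L(p,1))=p-3$ for all $p\ge3$.

At the other extreme, let $F_j$ be the Fibonacci numbers. The convergents of $F_j/F_{j-1}$ have Fibonacci numerators. By Carmichael's theorem, for $j>12$ some odd prime divides $F_j$ and no earlier Fibonacci number. Hence $c(L(F_j,F_{j-1}))=j-4$ for all $j>12$.
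\end{example}

\end{document}
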